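# Non-monotone Prandtl Flows in Sobolev Spaces: Two-Time Well-posedness and Uniqueness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the two-dimensional unsteady Prandtl system for velocity profiles with any finite number of curves of non-degenerate extrema. The outer flow is smooth and periodic, and its pressure gradient may have either sign. Near such curves the Cauchy problem has been solved only for data of Gevrey class 2. We prove that the system is locally well posed in Sobolev spaces once one function per curve, the extreme value of the velocity, is prescribed at the final time instead of the initial time. We also prove that the usual Cauchy problem has at most one solution of finite regularity.

The proofs continue the Crocco transformation through the zeros of the shear. In the new variables the equation dissipates an indefinite quadratic form, with one negative direction for each curve and no loss of tangential derivatives. The two-time conditions give this form a favorable sign at both ends of the time interval. For uniqueness, its negative part is controlled by a Carleman estimate for a scalar equation of order $1/2$.

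## 1. Introduction

The subject of this paper is the Prandtl system

$$
\begin{cases}
\partial_tu+u\partial_xu+v\partial_yu-\partial_{yy}u=-P,\qquad \partial_xu+\partial_yv=0,\\
(u,v)|_{y=0}=0,\qquad \lim_{y\to\infty}u=U(t,x),
\end{cases}\tag{1.1}
$$

for $(t,x,y)\in(0,T)\times\mathbb T\times(0,\infty)$. The outer flow $U$ is smooth, and $P=-\partial_tU-U\partial_xU$. The term $v\partial_yu$ costs one derivative in $x$. Whether this loss can be avoided depends on the sign of the shear $\omega=\partial_yu$.

For $\omega>0$ the theory is well developed. Oleinik obtained local solutions through the Crocco transformation [20], and energy proofs were found in [1, 19]. Global results are due to Xin and Zhang [22], Xin, Zhang and Zhao [23], and Jia, Lei and Yuan [12]. Gao, Tao, Xin, Yau and Zhao [7] recently proved that time-monotone semi-similar flows near a stagnation point converge to the Falkner–Skan layer and are nonlinearly stable. All these works require that $\omega$ does not vanish. Zhu and Wang [24] treat a class of data with degenerate critical points.

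In a reversed flow, an overshoot or a wall jet, the shear changes sign. Cowley, Hocking and Tutty [3] found that a non-degenerate extremum amplifies the tangential frequency $\xi$ at a rate of order $|\xi|^{1/2}$. Gérard-Varet and Dormy [8] proved linear ill-posedness in Sobolev spaces. Failure of Lipschitz dependence for the nonlinear problem was shown in [10, 11], and De Anna and Kortum [4] proved linear non-existence in Gevrey class 4. On the positive side, solutions exist for analytic data [21], for data that are analytic where they are not monotone [13], and for Gevrey data [9, 17]. Dietert and Gérard-Varet [5] reached Gevrey class 2 without structural assumptions.

These works leave two questions. First, does any well-posed problem replace Oleinik's when the profile has extrema and only finitely many derivatives? Second, is a non-monotone solution of finite regularity determined by its initial value?

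**Main result, informally.** The answer to both questions is yes. If the profile has $\ell$ curves of non-degenerate extrema, leave the $\ell$ extreme values of the velocity free at $t=0$ and prescribe them at $t=T$. For small $T$ this problem has a locally unique solution, which is a Lipschitz function of the data in Sobolev norms. Thus the whole obstruction to local existence is removed by adjusting $\ell$ functions of $x$. The Cauchy problem itself has at most one solution in the same class.

### 1.1. Well-posedness of the two-time problem

Fix a smooth profile $u_0(x,y)$, of any size, with the following properties.

- **(H1)** At $y=0$ we have $u_0=0$, $\partial_yu_0\neq0$ and $\partial_{yy}u_0=P(0,x)$.
- **(H2)** The functions $\partial_yu_0$ and $\partial_{yy}u_0$ have no common zero.
- **(H3)** For large $y$, $u_0=U(0,x)+\varsigma e^{-Z(x,y)}$ with $\varsigma=\pm1$. For some smooth $\lambda_0>0$ and $\mu_0$, the function $Z-\lambda_0(x)y-\mu_0(x)$ is rapidly decreasing with all its derivatives.

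Examples are the jet $\sinh y/\cosh^2y$ with $U=0$ and the reversed flow $2\tanh^3y-\tanh y$ with $U=1$. The zeros of $\partial_yu_0$ form closed *critical curves* $y_1(x)<\dots<y_\ell(x)$. Let $\sigma_j$ be the sign of $\partial_{yy}u_0$ on the $j$-th curve.

By (H2), the curve $y\mapsto(u_0,\partial_yu_0)$ in the $(u,\omega)$-plane is regular. We describe nearby profiles as graphs over it. Take a small $\delta_0\in(0,\frac14)$ and a smooth change of variable $y=\bar y(x,z)$, with $\bar y(x,0)=0$ and $\bar y_z>0$, such that

$$
\partial_yu_0(x,\bar y)=\sigma_j(z-j)\quad\text{for }|z-j|\le2\delta_0,\qquad Z(x,\bar y)=z\quad\text{for large }z.
$$

Near $z=j$ we write $w=z-j$. Let $(\bar u,\bar\omega)(t,x,z)$ be the extension of $(u_0,\partial_yu_0)(x,\bar y)$ to $t>0$ given in (A.1). Choose smooth functions $\alpha(z)$ and $\beta(z)$ as follows.

- The function $\alpha$ is supported in the intervals $|w|<2\delta_0$. There $\sigma_j\alpha\ge0$, and $\alpha=\sigma_j$ for $|w|\le\delta_0$.
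- The function $\beta$ vanishes on the intervals $|w|\le\delta_0$. Elsewhere $\beta\bar\omega<0$, and $\beta=\varsigma e^{-z}$ for large $z$.

The *hodograph unknown* $F(t,x,z)$ is defined by

$$
u=\bar u+\alpha F,\qquad \omega=\bar\omega+\beta F.\tag{1.2}
$$

Near the wall and at infinity, $F$ measures the shear at a given velocity, as in Crocco's transformation. Near $z=j$ it measures the velocity at a given shear. The $j$-th critical curve is the fixed level $z=j$, and the extreme value on it is $\bar u+\sigma_jF$.

Put $J=u_z/\omega$ and $q=\omega_z/J$, which represent $\partial y/\partial z$ and $\partial_{yy}u$. With $Y=\partial_t+u\partial_x$, eliminating $v$ between the equations for $u$ and $\omega$ gives

$$
\omega_z(Yu+P)-u_zY\omega=q\omega_z-\omega q_z,\qquad q|_{z=0}=P.\tag{1.3}
$$

Next fix $\psi\in C_c^\infty(-\delta_0,\delta_0)$ equal to $1$ near $0$, and put

$$
\chi(w)=\psi(w)-w\psi'(w),\qquad \chi_j(z)=\chi(z-j).
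$$

Take $\delta_1>0$ so small that $\chi=1$ on $[-2\delta_1,2\delta_1]$ and $\delta_1\int\chi^2<1$. Let $\rho(z)$ be a smooth function with the sign of $\bar\omega$, such that $\rho=\sigma_jw$ for $|w|\le\delta_1$, $|\rho|\ge|w|$ for $|w|\le2\delta_1$, and $|\rho|=1$ elsewhere. Define

$$
D=\rho^{-1}\partial_z,\qquad \mathbf g=(g,Dg),\qquad V=\{g\in H^1(0,\infty):Dg\in L^2\},\qquad \|g\|_V=\|\mathbf g\|_{L^2}.
$$

Our energy is the Hadamard finite part of $\int g\phi\,\rho^{-2}dz$. Explicitly, let $k(z)$ be smooth, supported in the intervals $|w|<\delta_1$, and equal to $\sigma_j$ near $z=j$. Then $b=\rho^{-2}+(k/\rho)'$ is smooth and bounded, and we set

$$
B(g,\phi)=\int_0^\infty\big(kD(g\phi)+b\,g\phi\big)\,dz,\qquad g,\phi\in V.\tag{1.4}
$$

Finally, write $H^{n,l}=H^n(\mathbb T;H^l(0,\infty))$. For functions on $0\le t\le T$ and $n\ge4$, set

$$
\|\mathbf S\|_{X^n}=\|\mathbf S\|_{L^2_tH^{n,0}}+\|\mathbf S_t\|_{L^2_tH^{n-2,0}}+\|\mathbf S\|_{L^\infty_tH^{n-2,1}}+\|\mathbf S(0)\|_{H^{n-2,2}}.
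$$

**Lemma 1.1.** *There are $T_*,\varepsilon_*,c\in(0,1)$ and a function $\mathcal Q=(\mathcal Q_0,\mathcal Q_1)$ of $(t,x,z,F,p)$, defined for $0\le t\le T_*$ and $|(F,p)|\le\varepsilon_*$, with the following properties.*

*(i) The function $\mathcal Q$ is smooth with bounded derivatives of all orders, and $\partial_p\mathcal Q_1\ge c$. Its restriction to $F=p=0$ lies in $C^\infty([0,T_*];H^\infty)$ and vanishes at $t=0$.*

*(ii) Let $T\le T_*$, $\mathbf F\in X^4$ and $|\mathbf F|\le\varepsilon_*$. Then $c\le J\le1/c$. For almost every $(t,x)$, the identity*

$$
B\big(F_t+(\bar u+\alpha F)F_x,\phi\big)+\int_0^\infty\mathcal Q(t,x,z,\mathbf F)\cdot\boldsymbol\phi\,dz=0\quad\text{for all }\phi\in V\tag{1.5}
$$

*holds if and only if (1.3) holds and $q(t,x,\cdot)\in H^2$ near each level $z=j$. In that case, for $|w|<\delta_1$,*

$$
\sigma_ju_w=wJ,\qquad \sigma_j(Yu+P)=(1-w\partial_w)J^{-1},\qquad J_t+(uJ)_x+(J^{-1})_{ww}=0.\tag{1.6}
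$$

The proof is in Appendix A. We call $F_0(x,z)$ *compatible* if $\mathcal Q_1(0,x,0,\mathbf F_0(x,0))=0$. This is the usual corner condition $\partial_{yy}u=P$. The two-time conditions are

$$
F|_{t=0}=F_0+\sum_{j=1}^\ell h_j(x)\chi_j(z),\qquad F(T,x,j)=m_j(x)\quad(1\le j\le\ell).\tag{1.7}
$$

Here $F_0$ and $m$ are given, while $F$ and $h$ are unknown.

**Theorem 1.2.** *Assume (H1)–(H3), and let $N\ge5$ be an integer. There are $\varepsilon,\delta,T_0,C>0$ such that the following holds. Let $0<T\le T_0$, let $F_0$ be compatible, and suppose that*

$$
d:=\|\mathbf F_0\|_{H^{N+1}}+\|m\|_{H^{N+1}}\le\delta.
$$

*Then (1.5), (1.7) has exactly one solution $(F,h)$ with $\|\mathbf F\|_{X^N}\le\varepsilon$. It satisfies*

$$
\|\mathbf F\|_{X^N}+\|h\|_{H^N}\le C(d+\sqrt T).\tag{1.8}
$$

*For two such sets of data,*

$$
\|\mathbf F-\mathbf F'\|_{X^{N-1}}+\|h-h'\|_{H^{N-1}}\le C\big(\|\mathbf F_0-\mathbf F_0'\|_{H^N}+\|m-m'\|_{H^N}\big).\tag{1.9}
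$$

To state the Eulerian version, let $\tilde u_0$ be close to $u_0$ and let $h$ be small. Define $\tilde u_0^h$ by moving each point $(y,\tilde u_0)$ of the graph near the $j$-th critical curve to

$$
\big(y-h_j(x)\psi'(w),\ \tilde u_0+\sigma_jh_j(x)\chi(w)\big),\qquad w=\sigma_j\partial_y\tilde u_0(x,y).\tag{1.10}
$$

Close to that curve, $\tilde u_0^h=\tilde u_0+\sigma_jh_j(x)$. Outside strips of width $O(\delta_0)$, $\tilde u_0^h=\tilde u_0$.

**Theorem 1.3.** *Assume (H1)–(H3), and fix $N\ge5$ and $L>1$. There are $\delta,T_0,C>0$ such that the following holds. Let $0<T\le T_0$, let $\tilde u_0-u_0$ be supported in $L^{-1}\le y\le L$, and let $M_1,\dots,M_\ell$ be functions on $\mathbb T$ with*

$$
d:=\|\tilde u_0-u_0\|_{H^{N+3}}+\sum_j\|M_j-u_0(\cdot,y_j(\cdot))\|_{H^{N+1}}\le\delta.
$$

*Then there are $h$, with $\|h\|_{H^N}\le C(d+\sqrt T)$, and a classical solution of (1.1) on $[0,T]$ with $u|_{t=0}=\tilde u_0^h$. At each time it has exactly $\ell$ critical curves, all non-degenerate. At time $T$ its values on them are $M_1,\dots,M_\ell$.*

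**Remark 1.4.** Close to the critical curves the initial shear is exactly $\partial_y\tilde u_0$, which need have only finitely many derivatives. To our knowledge these are the first general existence theorems of this kind. Estimate (1.9) is the type of bound that fails for the Cauchy problem [10, 11].

### 1.2. Uniqueness for the Cauchy problem

**Theorem 1.5.** *Let $T\le T_*$, and let $F^1,F^2$ solve (1.5) with $\mathbf F^i\in X^5$ and $|\mathbf F^i|\le\varepsilon_*$. If $\mathbf F^1(0)=\mathbf F^2(0)\in H^5$, then $F^1=F^2$ on $[0,T]$.*

No condition at $t=T$ and no smallness in $X^5$ is assumed. In particular, for fixed $F_0$ the map $m\mapsto h$ of Theorem 1.2 is injective.

**Remark 1.6.** On bounded ranges of $y$, the condition $\mathbf F\in X^5$ asks only for finite smoothness. At infinity it is a condition of Oleinik type on $\partial_yu/(U-u)$. The results are local in time and periodic in $x$. They do not cover zeros of the wall shear, merging critical curves, or Gaussian tails.

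*Proof strategy.* Near an extremum, the model for the linearized equation is

$$
g_t+\tfrac12w^2g_x=g_{ww}-\tfrac2wg_w.
$$

Its solutions satisfy

$$
\frac{d}{dt}\,\mathrm{f.p.}\!\iint\frac{g^2}{w^2}=-2\iint\frac{g_w^2}{w^2}.
$$

The instability of [3, 8] appears here as the Gaussian $e^{i\xi x+at-aw^2/2}$ with $a^2=i\xi/2$, whose energy is negative. The energy is nonnegative when $g|_{w=0}=0$, and $\rho$ was chosen so that it is negative on $\chi_j$. Under the homogeneous conditions (1.7), both endpoint terms therefore have the right sign.

For the Cauchy problem the sign at the final time is not available. We instead bound the negative part of the energy by the amplitude of the Gaussian. This amplitude solves a backward parabolic equation, to which a Carleman estimate applies.

Several ingredients have precedents. Away from the critical curves, the energy is a version of the monotone energy of [1, 19]. Vorticity serves as a coordinate in Brenier's work on convex hydrostatic flows [2], and the monotone and convex structures are combined in [9]. The use of opposite endpoint signs resembles the Lasry–Lions argument [15]. Duchon and Robert [6] solved the vortex sheet problem by leaving part of the initial data free. The Carleman argument follows the classical method for backward uniqueness [16].

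Section 2 proves Theorem 1.2, and Section 3 proves Theorem 1.5. Section 4 returns to the original variables. Appendix A contains the proof of Lemma 1.1.

## 2. The two-time problem in hodograph variables

We write $\|g\|_n=\|g\|_{H^n(\mathbb T;V)}$ and $|g|_n=\|g\|_{H^{n,0}}$. Since $V\subset L^\infty$ and $D$ is a derivation, $V$ is an algebra. Multiplication by $\alpha$, $\rho^2$, $\bar u$, or a $(t,x)$-derivative of $\bar u$ is bounded on $V$. Constants in this section are independent of $T$.

### 2.1. The indefinite energy

The form $B(g,\phi)$ depends only on the product $g\phi$, and

$$
|B(g,\phi)|\le C\big(\|g\|_V\|\phi\|_{L^2}+\|g\|_{L^2}\|\phi\|_V\big).\tag{2.1}
$$

Integration by parts in (1.4) gives two formulas:

- if $g\phi=O(w^2)$ at each level $z=j$, then $B(g,\phi)=\int g\phi\,\rho^{-2}dz$;
- if $g\phi$ is supported in $|w|<\delta_1$, then $B(g,\phi)=\int w^{-1}\partial_w(g\phi)\,dw$.

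Every $g\in V$ satisfies $g-g(j)=O(|w|^{3/2})$. Hence

$$
B(g,g)=\|g/\rho\|_{L^2}^2\ge0\qquad\text{if }g(1)=\dots=g(\ell)=0.\tag{2.2}
$$

On the other hand,

$$
-\kappa_j:=B(\chi_j,\chi_j)=-\frac2{\delta_1}+\int_{|w|>\delta_1}\frac{\chi^2}{\rho^2}\le-\frac1{\delta_1}+\int\chi^2<0.\tag{2.3}
$$

Define

$$
\mathcal LQ=\rho'Q-\rho Q_z,\qquad \Sigma\phi=\phi+\sum_j\frac2{\kappa_j}B(\phi,\chi_j)\chi_j,\qquad (g,\phi)_H=B(g,\Sigma\phi).
$$

**Lemma 2.1.**

*(a) The operator $\mathcal L$ maps $H^2$ to $V$. If $Q\in H^2$ and $Q(0)=0$, then $B(\mathcal LQ,\phi)=\int Q\,D\phi\,dz$.*

*(b) The form $(\cdot,\cdot)_H$ is an inner product on $V$. Its norm satisfies $c\|g\|_{L^2}\le|g|_H\le C\|g\|_V$ and $|B(g,\phi)|\le|g|_H|\phi|_H$.*

*(c) Let $f\in V$ and $\mathbf Q=(Q_0,Q_1)\in L^2$ satisfy $B(f,\phi)+\int\mathbf Q\cdot\boldsymbol\phi\,dz=0$ for all $\phi\in V$. Then $\|Q_1\|_{H^1}\le C(|f|_H+\|\mathbf Q\|_{L^2})$.*

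*Proof.* (a) For $|w|<\delta_1$ we have $D\mathcal LQ=-Q''$, which gives the first claim. For the second, localize $Q$. Away from the critical levels it is an integration by parts, because $\mathcal LQ/\rho^2=-(Q/\rho)'$. Near them it follows from
$$w^{-1}(\phi\,\mathcal LQ)'=Q\,D\phi-\sigma_j(Q'\phi)'.$$

(b) Write $g=g^0+\sum g(j)\chi_j$ and $c_j=B(g,\chi_j)$. By (2.2) and (2.3),

$$
|g|_H^2=B(g,g)+\sum_j\frac{2c_j^2}{\kappa_j}=\|g^0/\rho\|_{L^2}^2+\sum_j\Big(\kappa_jg(j)^2+2g(j)c_j+\frac{2c_j^2}{\kappa_j}\Big).
$$

Each bracket is positive definite, which gives the lower bound. The upper bound follows from (2.1). The map $\Sigma$ is a $B$-symmetric involution. It is therefore an isometry for $|\cdot|_H$, and $B(g,\phi)=(g,\Sigma\phi)_H$.

(c) Away from the critical levels, $(Q_1/\rho)'=f\rho^{-2}+Q_0$. Near $z=j$, take $\phi=\mathcal L\varphi$ with $\varphi\in C_c^\infty(|w|<\delta_1)$. By (a), $B(\phi,\chi_j)=0$ and $B(\phi,\phi)=\|\varphi'\|_{L^2}^2$. Thus $|\phi|_H=\|\varphi'\|_{L^2}$, and

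$$
\Big|\int Q_1\varphi''\Big|\le C(|f|_H+\|Q_0\|_{L^2})\|\varphi'\|_{L^2}.
$$

This bounds $Q_1''$ in $H^{-1}$, and hence $Q_1$ in $H^1$, near $z=j$. ∎

We denote by $H$ the completion of $V$ for $|\cdot|_H$.

### 2.2. A priori estimates and linear solvability

Let $\mathsf A(x,z)$ be the Jacobian of $\mathcal Q$ in $(F,p)$ at $t=F=p=0$. Given $\hat F$, put $\mathsf u=\bar u+\alpha\hat F$. Let $\Pi$ be the projection on the frequencies $|\xi|\le K$ in $x$. For a small constant $\theta>0$, set

$$
\mathcal B_n(e)=\sum_{i=0}^n\theta^i\int_{\mathbb T}B(\partial_x^ie,\partial_x^ie)\,dx.
$$

**Proposition 2.2.** *Let $n\ge2$, and let $\sup_t\|\hat F\|_2$ be small. Suppose that $e\in H^1_tH^n_xV\cap L^2_tH^{n+1}_xV$ satisfies*

$$
B(e_t+\mathsf ue_x,\phi)+\int\mathsf A\mathbf e\cdot\boldsymbol\phi\,dz=\langle\mathsf f,\phi\rangle\qquad(\phi\in V),
$$

*or that $e=\Pi e$ satisfies the projection of this equation. Put $R_n=\|\mathsf f\|_{H^n_xV'}+\|\hat F\|_n\|e\|_2$. Then, uniformly in $K$,*

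$$
\frac d{dt}\mathcal B_n(e)+c\|e\|_n^2\le C(|e|_n^2+R_n^2),\tag{2.4}
$$

$$
\frac d{dt}|e|_n^2\le C(\|e\|_n^2+R_n^2).\tag{2.5}
$$

*Proof.* Apply $\partial_x^i$ and test with $e_i=\partial_x^ie$. Since $B$ depends only on the product of its arguments, the transport term contributes

$$
\int_{\mathbb T}B\big([\partial_x^i,\mathsf u]e_x-\tfrac12\mathsf u_xe_i,\ e_i\big)\,dx.
$$

By (2.1), the part containing $\bar u$ is at most $C\|e\|_n|e|_n$. The part containing $\alpha\hat F$ is at most

$$
C\big(\|\hat F\|_2\|e\|_n+\|\hat F\|_n\|e\|_2\big)\|e\|_n.
$$

Here we used Fourier series with values in the algebra $V$, Young's inequality, and the bound $|(\xi+\xi')^i-\xi'^i||\xi'|\le C(|\xi||\xi'|^i+|\xi|^i|\xi'|)$.

Since $\partial_p\mathcal Q_1\ge c$, the term containing $\mathsf A$ is at least $c\|e_i\|_0^2-C|e|_n^2-C\|e\|_{i-1}^2$. The last term is absent for $i=0$. Multiplying by $\theta^i$ and summing gives (2.4).

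For (2.5), test with $\rho^2e_i$ and use $B(f,\rho^2e_i)=\int fe_i\,dz$ together with the same bounds. ∎

**Proposition 2.3.** *For each $n\ge4$ there are $\varepsilon_1,T_1,C>0$ with the following property. Let $T\le T_1$ and $\|\hat{\mathbf F}\|_{X^n}\le\varepsilon_1$. Let $\mathbf S=(S_0,S_1)$, and suppose that*

$$
\mathcal D:=\|\mathbf F_0\|_{H^{n+1}}+\|m\|_{H^{n+1}}+\|\mathbf S\|_{X^n}<\infty,\qquad \big(\mathsf A\mathbf F_0+\mathbf S(0)\big)_1\big|_{z=0}=0.
$$

*Then the equation*

$$
B(F_t+\mathsf uF_x,\phi)+\int(\mathsf A\mathbf F+\mathbf S)\cdot\boldsymbol\phi\,dz=0\qquad(\phi\in V),\tag{2.6}
$$

*with the conditions (1.7), has a unique solution with $\mathbf F\in X^n$. It satisfies $\|\mathbf F\|_{X^n}+\|h\|_{H^n}\le C\mathcal D$.*

*Proof.* Replace $F_0$ by $F_0+\sum(m_j-F_0(\cdot,j))\chi_j$, which only shifts $h$. For $f=F-F_0$, the conditions become

$$
f(0)=\sum_jh_j\chi_j,\qquad f(T,\cdot,j)=0.\tag{2.7}
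$$

Write $\mathbf Q=\mathsf A\mathbf F+\mathbf S$.

**Step 1. The truncated forward problem.** We seek $f=\Pi f$ and $h=\Pi h$ solving the projection of (2.6). First fix $h$ and ignore the condition at $t=T$.

Replace $\phi$ by $\Sigma\phi$. The time derivative becomes $(f_t,\phi)_H$. We have $\|\Sigma\phi-\phi\|_V\le C|\phi|_H$, and the transport term is at most $C_K\|f\|_V|\phi|_H$. Hence the remaining bilinear form is bounded on $V$, and on the diagonal it is at least $c\|\phi\|_V^2-C_K|\phi|_H^2$.

For such forms, Lions' theorem [18, Chapter 3] gives a unique solution in $L^2_tV\cap H^1_tV'\subset C_tH$, for any initial value in $H$ and any source in $L^2_tV'$. Since $Q_1=0$ at $t=z=0$, Lemma 2.1(a) shows that the equation prescribes

$$
f_t(0)=-\Pi\big(\mathsf uF_x+\rho^2Q_0+\mathcal LQ_1\big)\big|_{t=0}\in V.\tag{2.8}
$$

The theorem therefore also applies to the equation differentiated in time, and $f_t\in L^2_tV\cap H^1_tV'$. This regularity suffices to use (2.4) for $f_t$.

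In the next two steps we assume that $f$ satisfies both conditions in (2.7). Put

$$
\mathcal E^2=\|h\|_{H^n}^2+\int_0^T\|f\|_n^2\,dt,\qquad M=\sup_t\|f\|_{n-1}.
$$

**Step 2. Tangential derivatives.** Apply Proposition 2.2 to $e=f$. The terms containing $F_0$ and $\mathbf S$ form the source, and $\|R_n\|_{L^2_t}\le C(\mathcal D+\varepsilon_1M)$. By (2.2), (2.3) and (2.7),

$$
\mathcal B_n(f(T))\ge0,\qquad \mathcal B_n(f(0))\le-c\|h\|_{H^n}^2.
$$

Integrating (2.4) and (2.5) gives

$$
\mathcal E^2\le CT\sup_t|f|_n^2+C(\mathcal D+\varepsilon_1M)^2,\qquad \sup_t|f|_n^2\le C\mathcal E^2+C(\mathcal D+\varepsilon_1M)^2.
$$

For small $T_1$ it follows that

$$
\mathcal E\le C(\mathcal D+\varepsilon_1M).\tag{2.9}
$$

**Step 3. The time derivative.** Apply (2.4) at order $n-2$ to $e=f_t$. The source is $-B(\mathsf u_tF_x,\phi)-\int\mathbf S_t\cdot\boldsymbol\phi$, whose norm in $L^2_tH^{n-2}_xV'$ is at most $C(\mathcal D+M)$. The term $\|\hat F\|_{n-2}\|e\|_2\le C\varepsilon_1\|e\|_{n-2}$ is absorbed. By (2.8), $\|e(0)\|_{n-2}\le C(\mathcal D+\mathcal E)$.

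Testing the undifferentiated equation with $\chi_j$ gives

$$
\sup_t\|B(e,\chi_j)\|_{H^{n-2}}\le C(\mathcal D+M).
$$

Thus $\mathcal B_{n-2}(e)\ge c\|e\|^2_{H^{n-2}_xH}-C(\mathcal D+M)^2$. Gronwall's inequality now yields

$$
\sup_t\|f_t\|_{H^{n-2}_xH}+\|f_t\|_{L^2_tH^{n-2}_xV}\le C(\mathcal D+\mathcal E+M).\tag{2.10}
$$

Since $\frac d{dt}\|f\|_{n-1}^2\le C\|f_t\|_{n-2}\|f\|_n$, we obtain $M^2\le C\mathcal E(\mathcal D+\mathcal E+M)$. Hence $M\le C(\mathcal D+\mathcal E)$. For small $\varepsilon_1$, this and (2.9) give

$$
\mathcal E+M\le C\mathcal D.\tag{2.11}
$$

**Step 4. Existence and uniqueness.** The map $h\mapsto(f(T,\cdot,j))_j$ defined by Step 1 is an affine map of a finite-dimensional space to itself. By (2.11) with $\mathcal D=0$, its linear part is injective. Some $h$ therefore satisfies (2.7).

Let $K\to\infty$. A weak limit solves (2.6) and (1.7), and satisfies (2.10) and (2.11). Lemma 2.1(c), applied to the $x$-derivatives of (2.6), gives $\|Q_1\|_{L^\infty_tH^{n-2,1}}\le C\mathcal D$. The coefficient of $DF$ in $Q_1$ is smooth and bounded below, so $DF$ obeys the same bound. This completes the estimate in $X^n$.

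For uniqueness, repeat Step 2 at order $2$ for the difference of two solutions. Then $R_2\le C\varepsilon_1\|e\|_2$ is absorbed, and the difference vanishes. ∎

### Proof of Theorem 1.2

Put $\mathcal N(\mathbf F)=\mathcal Q(\cdot,\mathbf F)-\mathsf A\mathbf F$. For $n\ge4$, the space $X^n$ is an algebra and is stable under smooth functions, uniformly in $T$. This follows from Moser's inequalities in $x$, at fixed $(t,z)$, and the embedding $H^{n-2,1}\subset L^\infty_zH^{n-2}_x$.

By Lemma 1.1(i), $\mathcal N$ is the sum of three terms: a fixed smooth function vanishing at $t=0$, a linear term whose coefficient vanishes at $t=0$, and a quadratic remainder. For $\|\mathbf F\|_{X^N},\|\mathbf F'\|_{X^N}\le\varepsilon$ we therefore have

$$
\begin{aligned}
\|\mathcal N(\mathbf F)\|_{X^N}&\le C\big(\sqrt T+\|\mathbf F\|_{X^N}^2\big),\\
\|\mathcal N(\mathbf F)-\mathcal N(\mathbf F')\|_{X^{N-1}}&\le C(\sqrt T+\varepsilon)\|\mathbf F-\mathbf F'\|_{X^{N-1}}.
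\end{aligned}\tag{2.12}
$$

Consider the set of $\hat F$ such that $\|\hat{\mathbf F}\|_{X^N}\le\varepsilon$ and $\hat F(0)=F_0$ for $z\le\frac12$. It contains $F_0$ when $\delta$ is small. By weak compactness it is complete for the $X^{N-1}$ distance.

Map $\hat F$ to the solution $F$ of (2.6), (1.7) with $\mathbf S=\mathcal N(\hat{\mathbf F})$. The corner hypothesis of Proposition 2.3 is the compatibility of $F_0$. We get $\|\mathbf F\|_{X^N}\le C(\delta+\sqrt T+\varepsilon^2)$. This is at most $\varepsilon$ if we choose first $\varepsilon$, and then $\delta$ and $T_0$, small.

The difference of two images solves (2.6) with zero data. Its source is

$$
\mathbf S=\mathcal N(\hat{\mathbf F})-\mathcal N(\hat{\mathbf F}')+(kDf+bf,\ kf),\qquad f=\alpha(\hat F-\hat F')F'_x,
$$

where the last pair represents $B(f,\cdot)$. Since $\|\mathbf F'_x\|_{X^{N-1}}\le C\varepsilon$, Proposition 2.3 with $n=N-1$ and (2.12) give

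$$
\|\mathbf F-\mathbf F'\|_{X^{N-1}}\le C(\sqrt T+\varepsilon)\|\hat{\mathbf F}-\hat{\mathbf F}'\|_{X^{N-1}}.
$$

The map is thus a contraction. Its fixed points are exactly the solutions in the statement, and (1.8) follows from (2.12). The same difference estimate, applied to two fixed points with different data, gives (1.9). ∎

## 3. Uniqueness in hodograph variables

Let $F^1,F^2$ be as in Theorem 1.5, and put $g=F^1-F^2$. Constants may now depend on the two solutions. Subtract the equations and test with $g$ and with $\rho^2g$. The functions $\mathbf F^i_x$ are bounded and $\partial_p\mathcal Q_1\ge c$, so (2.1) gives, as in Proposition 2.2,

$$
\frac d{dt}\mathcal B_0(g)+c\|g\|_0^2\le C|g|_0^2,\qquad \frac d{dt}|g|_0^2\le C\|g\|_0^2.\tag{3.1}
$$

It remains to control the negative part of $\mathcal B_0(g)$.

### 3.1. Normal form near a critical curve

Fix $j$. After replacing $(x,u,P)$ by $(-x,-u,-P)$ in (1.6) if necessary, we may take $\sigma_j=1$.

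We first improve the regularity of each solution. Locally,
$$J\in L^\infty_tH^{3,1}\cap H^1_tH^{3,0}.$$
Hence $J$, $u$ and their first two $x$-derivatives are Hölder continuous in $(t,w)$, uniformly in $x$. For each $x$, the function $q=1/J$ is a strong solution of the uniformly parabolic equation

$$
q_t-q^2q_{ww}=q^2(uJ)_x.
$$

Its initial value lies in $C^{3,1/2}$, because $\mathbf F(0)\in H^5$. Apply the local Schauder estimates up to $t=0$ [14, Chapters III–IV] to this equation and then to its difference quotients in $x$. It follows that

$$
J_t,\quad J_{tx},\quad J_{xx},\quad \partial_x^i\partial_w^lJ\ \ (i\le1,\ l\le2)\qquad\text{are bounded for }|w|\le\delta_1/2.\tag{3.2}
$$

In this region $g=u^1-u^2$ and $Dg=J^1-J^2$. By (1.6),

$$
g_t+\partial_x(u^*g)+(1-w\partial_w)(d^*Dg)=0,\qquad u^*=\frac{u^1+u^2}2,\quad d^*=\frac1{J^1J^2}.
$$

By (3.2) we have the expansions

$$
u^*=u_c+\tfrac12J_cw^2+u_3w^3+O(w^4),\qquad d^*=d_c+O(w).
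$$

The coefficients depend on $(t,x)$, and $J_c,d_c\ge c$. The first remainder is still $O(w^4)$ after applying $\partial_x$ or $w\partial_w$.

Put $s=(d_c/J_c)^{1/4}$ and $\nu=(d_cJ_c)^{1/2}$, so that $J_cs^2=d_cs^{-2}=\nu$. Take a cutoff $0\le\zeta(\eta)\le1$ with small support, equal to $1$ near $0$, and define

$$
G(t,x,\eta)=s^{-1/2}\zeta(\eta)\,g(t,x,j+s\eta),\qquad r=G_\eta/\eta,\qquad \mathcal L_*=1-\eta\partial_\eta.
$$

The chain rule gives

$$
G_t+\partial_x(u_cG)+\tfrac12\eta^2\partial_x(\nu G)+\mathcal L_*(\nu r)=f_0G+\eta^2e_0+\mathcal L_*(\eta e_1)+\partial_x\big((f_3\eta^3+f_4\eta^4)G\big).\tag{3.3}
$$

Here $f_0=-(s_t+u_cs_x)/(2s)$, $f_3=-u_3s^3$, and $f_4(t,x,\eta)$ comes from the remainder of $u^*$. These three functions and their $x$-derivatives are bounded, and we may take $f_4$ compactly supported in $\eta$.

The term $e_0$ collects the other derivatives of the dilation, which carry a factor $\eta^2$ or $\eta\partial_\eta$. The term $e_1$ contains $(d^*-d_c)r/\eta$. Both also absorb the cutoff errors. Therefore

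$$
\|e_0\|_{L^2}+\|e_1\|_{L^2}\le C\|g\|_0.
$$

### 3.2. The unstable amplitude

Let $B_*(f,\phi)=\int_{\mathbb R}\eta^{-1}\partial_\eta(f\phi)\,d\eta$, extended bilinearly to complex functions. Put

$$
a(\xi)=(1+i\xi/2)^{1/2},\qquad E_\xi(\eta)=e^{-a(\xi)\eta^2/2}.
$$

Then $\operatorname{Re}a\simeq|a|\simeq\langle\xi\rangle^{1/2}$. Using Fourier series in $x$, define

$$
\widehat{\mathcal KG}(\xi)=\langle\xi\rangle^{-1/8}B_*(\hat G(\xi),E_\xi),\qquad A=A_j=\mathcal KG.
$$

Write $\operatorname{Op}(p)$ for the Fourier multiplier with symbol $p$, and set

$$
\mathsf R=\nu^{1/2}\operatorname{Op}(\operatorname{Re}a)\nu^{1/2},\qquad \mathsf I=u_c\partial_x+\tfrac12(\partial_xu_c)-\nu^{1/2}\operatorname{Op}(i\operatorname{Im}a)\nu^{1/2}.
$$

The operator $\mathsf R$ is symmetric and $\mathsf I$ is skew-symmetric.

We use one commutator estimate. Let $p$ be a scalar or $L^2_\eta$-valued symbol of order $\mu$ with $|\mu|\le\frac12$, meaning that $|p|+\langle\xi\rangle|p'|\le C\langle\xi\rangle^\mu$. For $-\frac12\le l\le1$,

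$$
\langle\xi\rangle^l|p(\xi)-p(\xi')|\le C\langle\xi-\xi'\rangle^2\langle\xi'\rangle^{l+\mu-1}.
$$

By Young's inequality,

$$
[\operatorname{Op}(p),f]:H^{l+\mu-1}\to H^l\quad\text{is bounded for }f\in H^3(\mathbb T).\tag{3.4}
$$

This applies to $u_c$ and to powers of $\nu$, uniformly in $t$.

**Proposition 3.1.** *The amplitudes belong to $H^1((0,T)\times\mathbb T)$ and satisfy*

$$
\mathcal B_0(g)\ge-C\sum_j\|A_j\|_{L^2}^2,\tag{3.5}
$$

$$
\|(\partial_t+\mathsf I-\mathsf R)A\|_{L^2}\le C\big(\|A\|_{H^{1/4}}+\|g\|_0\big).\tag{3.6}
$$

*Proof.* Write $G=G_0(t,x)+\eta^2G_1$. Hardy's inequality gives $\|G_1\|_{L^2}\le C\|r\|_{L^2}\le C\|g\|_0$. Since $B_*(1,E_\xi)=-\sqrt{2\pi a}$,

$$
\hat A=-\langle\xi\rangle^{-1/8}\sqrt{2\pi a}\;\hat G_0+\langle\xi\rangle^{-1/8}\int E_\xi\hat G_1\,d\eta.\tag{3.7}
$$

The first symbol is elliptic of order $1/8$. The second is an $L^2_\eta$-valued symbol of order $-1/4$. Together with (3.2), this gives $A\in H^1$, as well as

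$$
\|G_0\|_{H^{3/8}}\le C\big(\|A\|_{H^{1/4}}+\|g\|_0\big).\tag{3.8}
$$

**The lower bound.** Let $\Phi=\operatorname{Op}(\overline{E_\xi})G_0$ and $\phi_j=s^{1/2}(\zeta\Phi)|_{\eta=w/s}$. This function is real and has the same trace as $g$ at $z=j$. A change of variable and Parseval's identity give

$$
\Big|\int B(g,\phi_j)\,dx\Big|=\Big|\int B_*(G,\Phi)\,dx\Big|\le C\|A\|_{L^2}\|G_0\|_{H^{1/8}}.
$$

Moreover, $B_*(\zeta^2,|E_\xi|^2)\le B_*(1,|E_\xi|^2)=-2\sqrt{\pi\operatorname{Re}a}$. Hence

$$
\int B(\phi_j,\phi_j)\,dx\le-c\|G_0\|_{H^{1/8}}^2.
$$

Applying (2.2) to $g-\sum\phi_j$, we get

$$
\mathcal B_0(g)\ge\sum_j\int\big(2B(g,\phi_j)-B(\phi_j,\phi_j)\big)\,dx.
$$

This proves (3.5).

**The equation.** By direct differentiation and the identity in Lemma 2.1(a),

$$
B_*(G,E_\xi)=\int(r-aG)E_\xi\,d\eta,\qquad B_*(\mathcal L_*r,E_\xi)=-a\int rE_\xi\,d\eta.
$$

Since $a^2=1+i\xi/2$, it follows that

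$$
B_*\big(\tfrac{i\xi}2\eta^2G+\mathcal L_*r,\ E_\xi\big)=-aB_*(G,E_\xi)-B_*(\eta^2G,E_\xi).
$$

Apply $\mathcal K$ to (3.3), and use this identity for the Fourier coefficients of $\nu G$. The result is

$$
A_t+\partial_x\mathcal K(u_cG)-\operatorname{Op}(a)\mathcal K(\nu G)=\mathcal K\big(\eta^2\nu G+\text{right side of (3.3)}\big).\tag{3.9}
$$

By (3.4) and (3.7), the left side differs from $(\partial_t+\mathsf I-\mathsf R)A$ by at most $C(\|G_0\|_{H^{1/8}}+\|G_1\|_{L^2})$ in $L^2$.

For the right side, note that $\|\eta^lE_\xi\|_{L^2}\le C\langle\xi\rangle^{-l/4-1/8}$. Thus $f\mapsto\mathcal K(\eta^{2+l}f)$ gains $(l+1)/4$ derivatives in $x$. We estimate the terms in $L^2$ one at a time.

- The terms $\eta^2\nu G$ and $\eta^2e_0$ contribute at most $C\|g\|_0$.
- By (3.7), $f_0G$ contributes at most $C(\|G_0\|_{H^{1/8}}+\|G_1\|_{L^2})$.
- We have $B_*(\mathcal L_*(\eta e_1),E_\xi)=-a\int\eta e_1E_\xi\,d\eta$ and $\langle\xi\rangle^{-1/8}|a|\|\eta E_\xi\|_{L^2}\le C$. This term contributes at most $C\|g\|_0$.
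- In the last term of (3.3), $\mathcal K(\eta^3f_3G_0)=0$ by parity. For $\eta^4f_4G_0$ the gain is $3/4$, so it contributes at most $C\|G_0\|_{H^{1/4}}$. For $\eta^5(f_3+\eta f_4)G_1$ the gain is $1$, so it contributes at most $C\|G_1\|_{L^2}$.

Now (3.6) follows from (3.8). ∎

For $\tau>0$, put $\varphi(t)=t-t^2/(4\tau)$. Then $\frac12\le\varphi'\le1$ on $[0,\tau]$.

**Proposition 3.2.** *If $\tau$ is small and $\gamma\ge1/\tau$, every $f\in H^1((0,\tau)\times\mathbb T)$ vanishing at $t=0$ and $t=\tau$ satisfies*

$$
\int_0^\tau e^{-2\gamma\varphi}\big(\gamma\|f\|_{L^2}^2+\|f\|_{H^{1/4}}^2\big)dt\le C\tau\int_0^\tau e^{-2\gamma\varphi}\|(\partial_t+\mathsf I-\mathsf R)f\|_{L^2}^2\,dt,
$$

*with $C$ independent of $\tau$ and $\gamma$.*

*Proof.* By density we may take $f$ smooth. We have $\langle\mathsf Rf,f\rangle\ge c\|f\|_{H^{1/4}}^2$. By (3.2) and (3.4),

$$
|\langle(\mathsf R_t+[\mathsf I,\mathsf R])f,f\rangle|\le C\|f\|_{H^{1/4}}^2.
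$$

Put $f_\gamma=e^{-\gamma\varphi}f$ and $\mathsf M=\gamma\varphi'-\mathsf R$. In the next two formulas all norms are also taken in $L^2(0,\tau)$. Expanding the square and integrating the cross term by parts gives

$$
\|(\partial_t+\mathsf I+\mathsf M)f_\gamma\|^2\ge\|\mathsf Mf_\gamma\|^2+\frac\gamma{2\tau}\|f_\gamma\|^2-C\|f_\gamma\|_{H^{1/4}}^2.
$$

Since $\mathsf R=\gamma\varphi'-\mathsf M$ and $\gamma^{-1}\le\tau$,

$$
\gamma\|f_\gamma\|^2+\|f_\gamma\|_{H^{1/4}}^2\le C\gamma\|f_\gamma\|^2+C\gamma^{-1}\|\mathsf Mf_\gamma\|^2\le C\tau\Big(\|\mathsf Mf_\gamma\|^2+\frac\gamma{2\tau}\|f_\gamma\|^2\Big).
$$

Combining the two inequalities and taking $\tau$ small proves the claim. ∎

### Proof of Theorem 1.5

Write $[\![f]\!]=\int_0^\tau e^{-2\gamma\varphi}f\,dt$. Multiply (3.1) by $e^{-2\gamma\varphi}$ and integrate, using $g(0)=0$. The second inequality gives $\gamma[\![\,|g|_0^2\,]\!]\le C[\![\,\|g\|_0^2\,]\!]$. For large $\gamma$, the first inequality and (3.5) then give

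$$
[\![\,\|g\|_0^2\,]\!]\le C\gamma\sum_j[\![\,\|A_j\|_{L^2}^2\,]\!]+Ce^{-2\gamma\varphi(\tau)}.
$$

Let $\vartheta(t)$ equal $1$ on $[0,\tau/2]$ and vanish at $\tau$. Since $A_j(0)=0$, Proposition 3.2 applies to $\vartheta A_j$. By (3.6), for small $\tau$,

$$
\gamma[\![\,\|A_j\|_{L^2}^2\,]\!]\le C\tau[\![\,\|g\|_0^2\,]\!]+C_\tau\gamma e^{-2\gamma\varphi(\tau/2)}.
$$

After decreasing $\tau$ once more, we conclude that $[\![\,\|g\|_0^2\,]\!]\le C_\tau\gamma e^{-2\gamma\varphi(\tau/2)}$. Letting $\gamma\to\infty$ gives $g=0$ on $[0,\tau/2]$.

All coefficient bounds hold on the whole interval $[0,T]$. The argument can therefore be restarted at any time before $T$ at which $g$ vanishes. By continuity, $g=0$ on $[0,T]$. ∎

## 4. Returning to Eulerian variables

Let $F$ be given by Theorem 1.2, and define

$$
y(t,x,z)=\int_0^zJ(t,x,z')\,dz'.
$$

Since $c\le J\le1/c$, this is an increasing bijection of $[0,\infty)$. Let $u^E(t,x,y)$ be $u$ expressed in the variable $y$. The functions $\mathbf F$ and $\mathbf F_x$ are continuous, and hence so are

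$$
u^E_y=\omega,\qquad u^E_{yy}=q,\qquad u^E_x=u_x-\omega y_x.
$$

Also, $u$ and $y$ are $H^1$ in time with values in continuous functions. Thus $u^E$ is absolutely continuous in $t$, with $u^E_t=u_t-\omega y_t$.

Put $W=(q-P-Yu)/\omega$. Away from the critical levels, (1.3) and $u_z=\omega J$ give

$$
W_z=\frac{u_zY\omega-\omega(Yu)_z}{\omega^2}=-J_t-(uJ)_x.
$$

Near $z=j$, (1.6) gives $W=(J^{-1})_z$, which belongs to $H^1$ in $z$ by Lemma 1.1(ii). So $W$ has no jump across a critical curve. At the wall $W=0$. Consequently,

$$
v:=Yy+W=uy_x-\int_0^z(uJ)_x\,dz'=-\int_0^yu^E_x\,dy'.
$$

With this $v$,

$$
u^E_t+u^Eu^E_x+vu^E_y=Yu+\omega W=u^E_{yy}-P.
$$

This holds almost everywhere. All terms other than $u^E_t$ are continuous, so it holds classically. The boundary conditions follow because $u=0$ at $z=0$ and $u=U+\varsigma e^{-z}$ for large $z$. The shear vanishes exactly at the levels $z=j$, where $u^E_{yy}=\sigma_j/J\ne0$.

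### Proof of Theorem 1.3

Solve the equations

$$
\tilde u_0(x,y)=\bar u(0,x,z)+\alpha F_0,\qquad \partial_y\tilde u_0(x,y)=\bar\omega(0,x,z)+\beta F_0
$$

for $(y,F_0)$ as functions of $(x,z)$. When $\tilde u_0=u_0$, the solution is $(\bar y,0)$, and the Jacobian is $\alpha\partial_{yy}u_0-\beta\partial_yu_0>0$. The implicit function theorem gives a solution with

$$
\|y-\bar y\|_{H^{N+2}}+\|F_0\|_{H^{N+2}}\le Cd.
$$

The function $F_0$ vanishes near the wall, so it is compatible. Near $z=j$ we have $DF_0=\sigma_j(y-\bar y)_z$, and hence $\|\mathbf F_0\|_{H^{N+1}}\le Cd$.

Put $m_j=\sigma_j\big(M_j-\bar u(T,\cdot,j)\big)$. Then $\|m\|_{H^{N+1}}\le C(d+T)$. Theorem 1.2 and the reconstruction above give a classical solution whose extreme values at time $T$ are $M_j$.

Adding $h_j\chi_j$ to $F_0$ changes $u$ by $\sigma_jh_j\chi(w)$ and changes $J$ by $h_j\chi'(w)/w=-h_j\psi''(w)$. It therefore changes $y$ by $-h_j\psi'(w)$. This is the deformation (1.10), so the initial value is $\tilde u_0^h$. ∎

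## Appendix A. Structure of the hodograph equation

*Proof of Lemma 1.1.* We use the algebraic facts of Section 2.1, which do not depend on this lemma.

Let $\lambda(t,x)>0$ solve $\lambda_t+U\lambda_x=U_x\lambda$ with $\lambda(0)=\lambda_0$. Let $\zeta_0(z)$ be a cutoff equal to $1$ near $0$ and supported in $[0,\frac12)$. Let $\zeta_\infty(z)$ be a cutoff equal to $1$ near infinity and supported where $z$ is large. For a function $F_1(x,z)$ with $\mathbf F_1\in H^\infty$, to be chosen below, define

$$
\begin{aligned}
\bar u&=u_0(x,\bar y)+\zeta_\infty\big(U(t,x)-U(0,x)\big)+t\alpha F_1,\\
\bar\omega&=\partial_yu_0(x,\bar y)-\zeta_\infty\beta(\lambda-\lambda_0)+t\beta F_1.
\end{aligned}\tag{A.1}
$$

Then $\bar u$ and $D\bar u$ are smooth with bounded derivatives. The quantity

$$
\Delta=\alpha\omega_z-\beta u_z=\alpha\bar\omega_z-\beta\bar u_z+(\alpha\beta'-\alpha'\beta)F
$$

does not involve $F_z$. It is positive for small $t$ and $F$. Set

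$$
Q=\frac{\omega}{\rho\Delta}(q-\zeta_0P)-\varsigma\zeta_\infty\lambda^3,
$$

and define $\Gamma$ by

$$
\Delta^{-1}\big[\omega_z(Yu+P)-u_zY\omega-q\omega_z+\omega q_z\big]=YF+\Gamma-\mathcal LQ.\tag{A.2}
$$

On both sides, $YF$ has coefficient $1$, and $F_{zz}$ enters only through $\omega q_z/\Delta$. Thus $Q$ and $\Gamma$ are functions of $(t,x,z,F,p)$, where $p=DF$. They are smooth wherever $\omega\neq0$. From $q=\omega\omega_z/u_z$ we find

$$
\partial_pQ=-\omega^2/u_z^2=-J^{-2}.
$$

It remains to examine the critical levels and infinity. For $|w|\le\delta_1$ we have $\omega=\rho$, $\Delta=1$, and

$$
J=D\bar u+\sigma_jp,\qquad Q=q=\sigma_j/J,\qquad \Gamma=\sigma_j(\bar u_t+u\bar u_x+P).\tag{A.3}
$$

So $Q$, $\Gamma$ and the total derivative $D\Gamma$ are smooth functions of $(t,x,z,F,p)$ there.

For large $z$ we have $u=U+\varsigma e^{-z}$, $\Delta=e^{-2z}$ and $\omega=-\varsigma e^{-z}\Lambda$. Here $\Lambda=\bar\Lambda-F$, and $\bar\Lambda-\lambda\in C^\infty_tH^\infty$ by (H3). Substitution gives

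$$
J=\Lambda^{-1},\qquad Q=\varsigma\big(\Lambda^2(\Lambda-\Lambda_z)-\lambda^3\big),\qquad \Gamma=(\Lambda-\Lambda_z)(U_x+2\Lambda\Lambda_z)-Y\bar\Lambda.
$$

These functions have bounded derivatives. By the equation for $\lambda$, both $Q$ and $\Gamma$ belong to $C^\infty_tH^\infty$ when $F=0$. In all three regions $J$ is close to $\bar y_z$, which is bounded above and below.

Now define

$$
\mathcal Q_0=kD\Gamma+b\Gamma,\qquad \mathcal Q_1=k\Gamma-Q.
$$

Then $\partial_p\mathcal Q_1=J^{-2}$, and (1.5) reads

$$
B(YF+\Gamma,\phi)=\int Q\,D\phi\,dz.\tag{A.4}
$$

If (1.3) holds and $q\in H^2$ near the critical levels, then (A.4) follows from (A.2) and the localized computation in Lemma 2.1(a).

Conversely, assume (A.4). Test functions supported away from the critical levels give $YF+\Gamma=\mathcal LQ$ and $Q|_{z=0}=0$, which is (1.3). Next test with $\mathcal L\varphi$, where $\varphi\in C_c^\infty(|w|<\delta_1)$. By Lemma 2.1(a) and (A.3),

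$$
q_{ww}=-D(YF+\Gamma)=-\sigma_j\big(J_t+(uJ)_x\big)\in L^2.
$$

This proves (ii), including (1.6).

Finally, carry out the construction first with $F_1=0$, and then take for $F_1$ the value of $\mathcal LQ-\Gamma$ at $t=0$, $F=0$. The formulas above show that $\mathbf F_1\in H^\infty$. With this choice in (A.1), the function $F=0$ satisfies (1.3) at $t=0$, the wall condition being part of (H1). Hence $\int\mathcal Q(0,x,z,0,0)\cdot\boldsymbol\phi\,dz=0$ for all $\phi\in V$. Subtracting $\mathcal Q(0,x,z,0,0)$ from $\mathcal Q$ leaves (1.5) unchanged and gives (i). ∎
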